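\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\newcommand\ex{\ensuremath{\mathrm{ex}}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\HH{{\mathbb H}}
\newcommand\II{{\mathbb I}}
\newcommand\eps{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\title{Transcendental exponents for generalized Tur\'an problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Fix graphs $H$ and $F$, and let $\ex(n,H,F)$ be the largest number of copies of $H$ in an $F$-free graph on $n$ vertices. We call $\alpha$ the \emph{exponent} of this function if $\ex(n,H,F)=n^{\alpha+o(1)}$. We show that exponents need not be rational, even when $F$ is the book $B_2$, i.e., $K_4$ minus an edge. Our results are the following.
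\begin{enumerate}
\item[(i)] There is a connected graph $H$ for which $\ex(n,H,B_2)$ has a transcendental exponent.
\item[(ii)] Every real algebraic number differs by an integer from the exponent of $\ex(n,H,B_2)$ for some connected graph $H$.
\item[(iii)] Both statements also hold for the ordinary Tur\'an numbers of finite families of uniform hypergraphs.
\end{enumerate}
\end{abstract}

\section{Introduction}

Let $F$ be a graph. A graph with no subgraph isomorphic to $F$ is called \emph{$F$-free}, and the \emph{Tur\'an number} $\ex(n,F)$ is the largest number of edges in such a graph on $n$ vertices. When $\chi(F)\ge 3$, this number is asymptotic to a known multiple of $n^2$. For bipartite $F$ even its order of magnitude is usually unknown. Erd\H os and Simonovits \cite{ES} conjectured that the order is always $n^\alpha$ for some rational $\alpha$. In the other direction, every rational can be attained by forbidding a finite family.

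\begin{theorem}[Bukh and Conlon \cite{BC}]
For every rational $1<\alpha<2$ there is a finite family $\cF$ of graphs with $\ex(n,\cF)=\Theta(n^\alpha)$.
\end{theorem}

Earlier, Frankl \cite{Fr} showed that every rational $\alpha\ge1$ is attained by a finite family of $r$-uniform hypergraphs, where $r$ depends on $\alpha$.

In \emph{generalized Tur\'an problems} one counts copies of a fixed graph $H$ in place of edges. The largest number of copies of $H$ in an $F$-free graph on $n$ vertices is denoted $\ex(n,H,F)$. Alon and Shikhelman \cite{AS} began the systematic study of this function; see \cite{survey} for a survey.

Gerbner and Palmer \cite{GP} asked when the maximum is attained by a Tur\'an graph. Among other results, they showed that this is so when $H$ is $C_4$ or $P_4$ and $F=B_2$. Here the \emph{book} $B_t$ consists of $t$ triangles on a common edge. They also conjectured that the Tur\'an graph is extremal for any $H$ when $F$ is a large enough clique. This was proved by Morrison, Nir, Norin, Rz\k a\.zewski and Wesolek \cite{MNNRW}; see \cite{ZKW} for a recent improvement.

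In all of these cases $\ex(n,H,F)$ has order $n^{|V(H)|}$. This order fails precisely when $F$ is contained in a blow-up of $H$ \cite{AS}, and then the first task is to find the correct power of $n$. If $F$ is a tree, the power is an integer, by a theorem of Letzter \cite{Le}. Fractions occur as well. For instance, $\ex(n,K_3,C_5)$ has order $n^{3/2}$ \cite{BG}, and its asymptotic value was recently determined in \cite{CGZZ}. English, Halfpap and Krueger \cite{EHK} obtained all rationals between $1$ and $r$ by counting $K_r$ and forbidding a family.

As noted in \cite{survey}, the conjecture of Erd\H os and Simonovits does not carry over literally to this setting.

\begin{theorem}[Ruzsa and Szemer\'edi \cite{RS}, Alon and Shikhelman \cite{AS}]\label{RSz}
For every $t\ge2$ we have $n^{2-o(1)}\le \ex(n,K_3,B_t)=o(n^2)$.
\end{theorem}

The result of Ruzsa and Szemer\'edi gives the same behavior for hypergraph Tur\'an numbers. In both cases the conjecture fails only by a factor $n^{o(1)}$, and the following notion ignores such factors.

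\begin{defn}
A function $f$ has \emph{exponent} $\alpha$ if $f(n)=n^{\alpha+o(1)}$.
\end{defn}

The question that remains is whether exponents are always rational. We show that they are not: already $\ex(n,H,B_2)$ can have a transcendental exponent, and so can the Tur\'an number of a finite family of hypergraphs. Irrational Tur\'an \emph{densities} of hypergraphs are known (see Pikhurko \cite{Pi}). To our knowledge, no irrational exponent was known for either problem.

Our proofs use entropy, and several ingredients come from earlier work. The connection between entropy and counting under functional dependencies was developed in database theory by Gottlob, Lee, Valiant and Valiant \cite{GLVV} and by Gogacz and Toru\'nczyk \cite{GT}. Gluing conditionally independent copies of a random vector is the method of Zhang and Yeung \cite{ZY}. Mat\'u\v s \cite{Ma} iterated it to obtain infinitely many information inequalities. Linear maps are encoded by random variables in the undecidability proofs of K\"uhne and Yashfe \cite{KY} and Li \cite{Li}. Summing a recursion for dimensions against a power series goes back to Golod and Shafarevich \cite{GS}.

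The new step is a way to simulate \emph{all} powers of a linear map by finitely many constraints on entropies, with an error that grows only linearly in the power. These errors can be summed against exponentially decreasing weights. This produces inequalities whose best constants are irrational.

In Section~\ref{book} we state the main theorem and reduce it to a statement about systems of functional dependencies, which we call networks. In Section~\ref{hyper} we make the same reduction for hypergraphs. The networks are constructed in Section~\ref{networks}, and Section~\ref{rema} contains some remarks and conjectures.

\section{Forbidding a book}\label{book}

Let
\[
\tau=\sum_{j\ge0}3^{-j-1}\,2^{-2^j}=0.1968\ldots.
\]

\begin{theorem}\label{main}
Let $\theta$ be $\tau$ or any real algebraic number. For every large enough integer $m$ there is a connected graph $H$ such that for every fixed $t\ge2$,
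\[
\ex(n,H,B_t)=n^{m-\theta+o(1)}.
\]
\end{theorem}

The number $\tau$ is transcendental. Indeed, a theorem of Ridout \cite{Ri} states that if $\alpha$ is real algebraic and $c>1$, then only finitely many rationals $a/b$, with all prime factors of $b$ in a given finite set, satisfy $0<|\alpha-a/b|<b^{-c}$. The $j$th partial sum of $\tau$ has a denominator dividing $b=3^{j+1}2^{2^j}$. Its distance from $\tau$ is positive and less than $2^{-2^{j+1}}$, which is less than $b^{-3/2}$ for large $j$.

All random variables in this paper take finitely many values, and logarithms have base~$2$. We write $\HH$ for entropy and $\II$ for mutual information. For a family $X=(X_v)_{v\in V}$ and $S\subseteq V$, let $X_S=(X_v)_{v\in S}$.

A \emph{system} is a finite set $V$ together with some \emph{dependencies} $S\to T$, where $S$ and $T$ are non-empty subsets of $V$. A \emph{solution} is a family of random variables $X=(X_v)_{v\in V}$ such that $X_T$ is a function of $X_S$ for every dependency $S\to T$. A solution is \emph{linear} if all the $X_v$ are linear functions of one uniformly random element of a finite vector space over $\mathbb F_2$. Taking $N$ independent copies of a linear solution gives a linear solution, its \emph{$N$th power}, in which all entropies are multiplied by $N$.

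\begin{defn}
A \emph{join} $(w;x,y)$ is the pair of dependencies $\{w\}\to\{x,y\}$ and $\{x,y\}\to\{w\}$, where $w,x,y$ need not be distinct. A \emph{network} is a system made of joins, and the elements of $V$ are its \emph{nodes}. A network \emph{has value} $\lambda$ if every solution satisfies
\[
\HH(X_V)\le\lambda\max_{v\in V}\HH(X_v),
\]
and there are linear solutions for which $\HH(X_V)/\max_v\HH(X_v)$ is arbitrarily close to $\lambda$.
\end{defn}

Values add under disjoint unions of networks. The upper bound follows from subadditivity of entropy. For the lower bound, take independent powers of linear solutions with equal values of $\max_v\HH(X_v)$. In particular, adding a node that lies in no join increases the value by~$1$.

Taking powers of nearly optimal linear solutions also gives the following fact.
\begin{equation}\label{large}
\begin{minipage}{0.85\textwidth}
A network with value $\lambda$ has, for each $q$, a solution in which every $X_v$ takes at most $q$ values and $X_V$ takes $q^{\lambda-o(1)}$ values.
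\end{minipage}
\end{equation}

We prove the next theorem in Section~\ref{networks}.

\begin{theorem}\label{network}
Let $\theta$ be $\tau$ or any real algebraic number. There is a network with value $m-\theta$ for some integer $m$.
\end{theorem}

Since we can add nodes that lie in no join, Theorem~\ref{main} follows from Theorem~\ref{network} and the following lemma.

\begin{lemma}\label{graph}
For every network with $s$ joins and value $\lambda$, there is a connected graph $H$ such that $\ex(n,H,B_t)=n^{\lambda+27s+o(1)}$ for every fixed $t\ge2$.
\end{lemma}

\begin{proof}
A \emph{connector} is a path $z_0z_1\dots z_6$ together with three \emph{hubs} $c_1,c_2,c_3$, where $c_i$ is adjacent to $z_{i-1},z_i,z_{i+2}$ and $z_{i+3}$. It contains exactly six triangles, namely $z_{i-1}z_ic_i$ and $z_{i+2}z_{i+3}c_i$ for $i=1,2,3$, and these are edge-disjoint.

To build $H$, start with the node set $V$ as an independent set, each node being labeled by itself. For every join $(w;x,y)$ add three triangles on new vertices, with labels $(w,x,y)$, $(w,w,x)$ and $(w,w,y)$. Link each of these new vertices $u$ to its label $v$ by a connector with $z_0=v$ and $z_6=u$, whose other vertices are new. Finally, add as few edges as possible to make the graph connected.

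The graph $H$ has $9s$ connectors and $27s$ hubs. Its only triangles are those belonging to joins and to connectors. Hence every edge of $H$ is in at most one triangle.

\smallskip
\textbf{Upper bound.} Let $G$ be a $B_t$-free graph on $n$ vertices, and fix an ordering of $V(G)$. The ends of any edge of $G$ have at most $t-1$ common neighbors. For an embedding $\phi$ of $H$ into $G$, record the images of the hubs. Also record, for every triangle $uu'u''$ of $H$ in every order, the position of $\phi(u'')$ among the common neighbors of $\phi(u)$ and $\phi(u')$. There are $O(n^{27s})$ possible records.

Fix a record, and let $\phi$ be chosen uniformly among the embeddings with this record. The images of any two vertices of a triangle determine the image of the third. The images of the hubs are constant, so the images of consecutive vertices on the path of a connector determine each other. Therefore $X_v=\phi(v)$, for $v\in V$, determines and is determined by the image of any vertex labeled $v$. In particular, $X_V$ determines $\phi$.

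The three triangles of a join $(w;x,y)$ now show that $(X_x,X_y)$ determines $X_w$, and that $X_w$ determines $X_x$ and $X_y$. Thus $X$ is a solution, and $\HH(\phi)=\HH(X_V)\le\lambda\log n$. So at most $n^\lambda$ embeddings have the given record, and $G$ contains $O(n^{\lambda+27s})$ copies of $H$.

\smallskip
\textbf{Lower bound.} It is enough to construct a $B_2$-free graph. Choose a prime $p$ with $n/(2|V(H)|)\le p\le n/|V(H)|$. Take a solution $X$ given by (\ref{large}) with $q=p$, and regard each $X_v$ as taking values in $\mathbb Z_p$.

Consider the following maps $\phi:V(H)\to\mathbb Z_p$. Pick a possible value of $X_V$, and assign the value of $X_v$ to all vertices labeled $v$. Assign arbitrary values to the hubs. On each connector put
\[
\phi(z_i)=\phi(z_{i-1})+\phi(c_i)\quad\text{and}\quad \phi(z_{i+3})=\phi(z_{i+2})-\phi(c_i)\qquad(i=1,2,3).
\]
This is consistent, as it gives $\phi(z_6)=\phi(z_0)$. We obtain $p^{\lambda+27s-o(1)}$ maps.

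We now thin out these maps as in the construction for Theorem~\ref{RSz}. By Behrend's theorem \cite{Be}, there is a set $S\subseteq\mathbb Z_p$ of size $p^{1-o(1)}$ in which $a+b=2c$ implies $a=b=c$. The vertices of each triangle $T$ of a connector can be named $z,z',c$ so that $c$ is the hub and $\phi(z')=\phi(z)+\phi(c)$ for all our maps. Choose a random translate $S_T$ of $S$, independently for each such $T$. Keep $\phi$ if $\phi(z)-\phi(c)\in S_T$ for every $T$. Each map is kept with probability $p^{-o(1)}$, so for some choice of translates we keep $p^{\lambda+27s-o(1)}$ maps.

Let $G$ have vertex set $V(H)\times\mathbb Z_p$. Join $(u,\phi(u))$ to $(u',\phi(u'))$ for every edge $uu'$ of $H$ and every kept map $\phi$. Different kept maps give different copies of $H$ in $G$.

It remains to check that every edge of $G$ is in at most one triangle. Each triangle of $G$ projects to a triangle $T$ of $H$, and each edge of $H$ is in at most one triangle. So it suffices to show that, in a triangle of $G$ over a given $T$, any two of the three values in $\mathbb Z_p$ determine the third.

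Suppose first that $T$ belongs to a join $(w;x,y)$. The value at its first vertex is a value of $X_w$, and the two edges at this vertex force the other values to be the corresponding functions of it. Hence the triple is a possible value of $(X_w,X_x,X_y)$, $(X_w,X_w,X_x)$ or $(X_w,X_w,X_y)$, according to the labels of $T$. In each case any two entries determine the third.

Suppose now that $T=zz'c$ belongs to a connector, and let the values be $a,a',b$, respectively. The three edges show that $a-b$, $a'-2b$ and $2a-a'$ all lie in $S_T$. The last two have sum $2(a-b)$, so all three are equal. Thus $a'=a+b$, and again any two values determine the third.
\end{proof}

\section{Forbidding hypergraphs}\label{hyper}

For a family $\cF$ of $r$-uniform hypergraphs, let $\ex_r(n,\cF)$ be the largest number of edges in an $r$-uniform hypergraph on $n$ vertices that contains no member of $\cF$.

\begin{theorem}\label{hyperthm}
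Let $\theta$ be $\tau$ or any real algebraic number. For every large enough integer $m$ there are $r$ and a finite family $\cF$ of $r$-uniform hypergraphs such that
\[
\ex_r(n,\cF)=n^{m-\theta+o(1)}.
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{network}, after adding nodes that lie in no join, there is a network with value $\lambda=m-\theta$. Let $V$ be its node set and $r=|V|$. Call $M\subseteq V$ \emph{closed} if $S\subseteq M$ implies $T\subseteq M$ for every dependency $S\to T$. Observe that $X$ is a solution if and only if any two possible values of $X_V$ agree on a closed set of nodes.

Call an edge $e$ of an $r$-uniform hypergraph \emph{good} if there is a bijection $\phi_e:V\to e$ such that $\phi_e^{-1}(e\cap e')$ is closed for every edge $e'$. Let $\cF$ consist of the hypergraphs with at most $2^r$ edges and no isolated vertices in which some edge is not good. This family is finite. Whether $e$ is good depends only on the sets $e\cap e'$, and there are at most $2^r$ of these. Hence a hypergraph is $\cF$-free if and only if all of its edges are good.

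For the lower bound, take a solution given by (\ref{large}) with $q=\lfloor n/r\rfloor$. For each possible value $(x_v)_{v\in V}$ of $X_V$ form the edge $\{(v,x_v):v\in V\}$. All edges are good, and there are $n^{\lambda-o(1)}$ of them.

For the upper bound, let $\cG$ be $\cF$-free on $n$ vertices, and fix a bijection $\phi_e$ as above for every edge $e$. Color the vertices randomly with the elements of $V$. Keep $e$ if $\phi_e(v)$ has color $v$ for every $v\in V$. For some coloring at least $r^{-r}|E(\cG)|$ edges are kept. If $e$ and $e'$ are kept, then the set of nodes on which $\phi_e$ and $\phi_{e'}$ agree is $\phi_e^{-1}(e\cap e')$, which is closed. So $X_v=\phi_e(v)$, for a uniformly random kept edge $e$, defines a solution. Therefore at most $n^\lambda$ edges are kept.
\end{proof}

\section{Constructing networks}\label{networks}

This section proves Theorem~\ref{network}. We first show that a network can optimize any integer combination of entropies. We then express recursions for the ranks of the powers of a linear map by such combinations. Finally we choose the recursions.

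\subsection{Minimizing a combination of entropies}

A \emph{form} of a system on a set $E$ is an expression $\psi(X)=\sum_{\emptyset\ne S\subseteq E}c_S\HH(X_S)$ with integer coefficients. Conditional mutual informations are examples of forms.

\begin{lemma}\label{form}
Let $\psi$ be a form of a system on $E$. Suppose that every solution satisfies $\psi(X)\ge\mu\,\HH(X_E)$, and that there are linear solutions for which $\psi(X)/\HH(X_E)$ is arbitrarily close to $\mu$. Then there is a network with value $m-\mu$ for some integer $m$.
\end{lemma}

\begin{proof}
Write $\psi$ as a sum of $r\ge1$ terms $\pm\HH(X_S)$, of which $r^-$ have a minus sign. For each term $-\HH(X_S)$ add a new element $c$ and the dependencies $E\to\{c\}$ and $S\cup\{c\}\to E$. Then $\HH(X_c)\ge\HH(X_E)-\HH(X_S)$ in every solution. Every linear solution can be extended so that equality holds, by extending a basis of linear functionals for $X_S$ to one for $X_E$. Replace the term $-\HH(X_S)$ by $\HH(X_c)$. We obtain a form
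\[
\psi'(X)=\sum_{j=1}^r\HH(X_{T_j})
\]
that satisfies the hypotheses with $\mu'=\mu+r^-$ in place of $\mu$. Clearly $\mu'\le r$.

Next, for each $j$ add elements $c_{j1},\dots,c_{jr}$ and the two dependencies between $T_j$ and $\{c_{j1},\dots,c_{jr}\}$. We write $E$ also for the enlarged set. This does not change $\HH(X_E)$, since the old variables determine the new ones.

The nodes of our network are the non-empty subsets of $E$, together with new nodes $p_j$ and $q_{ji}$ for $1\le i,j\le r$. There are three kinds of joins:
\begin{itemize}
\item $(S\cup T;S,T)$ for all non-empty $S,T\subseteq E$;
\item $(S;S,T)$ for every dependency $S\to T$ of the system;
\item $(q_{ji};\{c_{ji}\},p_j)$ for all $i$ and $j$.
\end{itemize}

Take a solution of the network in which all nodes have entropy at most $h$. The variables at the singletons form a solution $X$ of the system, and the variable at a node $S$ carries the same information as the tuple $X_S$. In particular, $\HH(X_E)\le h$. For all $i$ and $j$ we have
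\[
\HH(X_{p_j}\mid X_E)\le\HH(X_{p_j}\mid X_{c_{ji}})=\HH(X_{q_{ji}})-\HH(X_{c_{ji}})\le h-\HH(X_{c_{ji}}).
\]
Averaging over $i$ gives $\HH(X_{p_j}\mid X_E)\le h-\HH(X_{T_j})/r$. Therefore the joint entropy of all nodes is at most
\[
\HH(X_E)+rh-\frac{\psi'(X)}r\le rh+\Big(1-\frac{\mu'}r\Big)\HH(X_E)\le\Big(r+1-\frac{\mu'}r\Big)h.
\]

Conversely, let $X$ be the $r$th power of a linear solution that is nearly optimal for $\psi'$, and put $h=\HH(X_E)$. Let $X_{c_{ji}}$ be the part of $X_{T_j}$ that comes from the $i$th factor. Let the $X_{p_j}$ be uniform strings of $h-\HH(X_{T_j})/r$ bits, independent of each other and of $X$. The joins define the remaining nodes. Every node has entropy at most $h$, and the joint entropy is $(r+1)h-\psi'(X)/r$.

Thus the network has value $r+1-\mu'/r$. The disjoint union of $r$ copies of it has value $r^2+r-r^--\mu$.
\end{proof}

\subsection{Iterating a linear map}

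A \emph{module} is a finite vector space over $\mathbb F_2$ equipped with a linear map $\sigma$ from the space to itself. Submodules are $\sigma$-invariant subspaces, and homomorphisms are linear maps that commute with $\sigma$.

A \emph{scheme} is a finite set of \emph{names}, together with finitely many conditions of the following types on modules $M_i$ indexed by the names.
\begin{enumerate}
\item[(A)] $\bigoplus_{i\in I}M_i\cong\bigoplus_{j\in J}M_j$, where $I$ and $J$ are non-empty multisets of names.
\item[(B)] $M_j\cong\sigma M_i$.
\item[(C)] $M_i$ has a submodule isomorphic to $M_j$ with quotient isomorphic to $M_l$.
\end{enumerate}
A \emph{realization} is a choice of modules that satisfies the conditions.

For $\delta\ge0$, a \emph{$\delta$-profile} assigns to each name $i$ real numbers $f_k(i)$, for $k\ge0$, with $0\le f_k(i)\le f_0(i)$. For every $k\ge0$ and every condition of the scheme, we require the corresponding inequality below.
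\begin{enumerate}
\item[(A$'$)] $\big|\sum_{i\in I}f_k(i)-\sum_{j\in J}f_k(j)\big|\le(k+1)\delta$.
\item[(B$'$)] $|f_k(j)-f_{k+1}(i)|\le(k+1)\delta$.
\item[(C$'$)] $f_{2k}(i)\le f_k(j)+f_k(l)+(k+1)\delta$.
\end{enumerate}
For example, $f_k(i)=\dim\sigma^kM_i$ is a $0$-profile for any realization. The next proposition obtains profiles from arbitrary random variables, with no linear structure assumed.

\begin{proposition}\label{simulate}
For every scheme there are a system, a non-negative form $\eps$ and a constant $C$ with the following properties. The system has a distinguished variable $A_i$ for each name $i$, and:
\begin{enumerate}
\item[(a)] for every realization there is a linear solution with $\eps=0$, with $\HH(A_i)=\dim M_i$ for all $i$, and with joint entropy at most $C\sum_i\dim M_i$;
\item[(b)] for every solution there is a $C\eps$-profile with $f_0(i)=\HH(A_i)$ for all $i$.
\end{enumerate}
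\end{proposition}

\begin{proof}
We describe the system together with the linear solution in (a). The variables, the dependencies and the form will depend only on the scheme.

Let $\rho$ be an integer that is large in terms of the scheme. Given a realization, let $W$ be the direct sum of $\rho$ copies of every $M_i$. We will list finitely many \emph{views} $u$, each of which is a homomorphism $\pi_u$ from $W$ to a module. The system has two variables $A_u,B_u$ for each view and two further variables $Y,Z$. In the linear solution we choose $a,b\in W$ uniformly and independently, and put
\[
A_u=\pi_ua,\qquad B_u=\pi_ub,\qquad Y=b+\sigma a,\qquad Z=a+b.
\]
For a set $U$ of views we write $\pi_U$ and $A_U$ for the corresponding tuples. We write $A$ and $B$ for the tuples over all views. The form $\eps$ is the sum of the \emph{defects} listed below.

For every view $u$ we impose the dependencies
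\begin{equation}\label{step}
\{A_u,Y\}\to B_u,\qquad \{B_u,Z\}\to A_u,\qquad \{A_u,Z\}\to B_u.
\end{equation}
They hold in the linear solution because $B_u=\sigma A_u+\pi_uY$ and $A_u+B_u=\pi_uZ$. The first two defects are $\II(A;Y)$ and $\II(B;Z)$.

The \emph{basic views} are the projections of $W$ onto its summands. Each name $i$ has $\rho$ basic views, and we identify $i$ with the first of them. This defines $A_i$. For every basic view $u$ we take the defect $\II(A_u;A_U)$, where $U$ is the set of all other basic views.

We use the following operation several times. Suppose that $U$ and $V$ are sets of views such that, in the linear solution, $A_U$ and $A_V$ are independent and uniform on isomorphic modules. Let $\varphi$ be an isomorphism from the second module to the first. To \emph{compare} $U$ and $V$ means to add the view $\pi_p=\pi_U+\varphi\pi_V$, the dependencies $\{A_V,A_p\}\to A_U$ and $\{A_U,A_p\}\to A_V$, and the defects $\II(A_U;A_p)$ and $\II(A_V;A_p)$.

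We compare every two basic views of the same name. The conditions of the scheme are treated as follows.
\begin{itemize}
\item For a condition (A), choose disjoint sets $U$ and $V$ of basic views whose multisets of names are $I$ and $J$, and compare them.
\item For a condition (B), choose distinct basic views $u,v$ with names $i,j$. Add the view $\pi_{u'}=\sigma\pi_u$ and compare $u'$ with $v$. Impose
\begin{equation}\label{shift}
\{A_{u'},Y\}\to B_u,\qquad\{B_u,Y\}\to A_{u'}.
\end{equation}
These hold because $B_u=A_{u'}+\pi_uY$.
\item For a condition (C), choose distinct basic views $u,v,w$ with names $i,j,l$. Let $\iota:M_j\to M_i$ be the embedding and $\kappa:M_i\to M_l$ the quotient map. Add the views $\pi_q=\kappa\pi_u$ and $\pi_p=\pi_u+\iota\pi_v$, and compare $q$ with $w$. Impose $\{A_v,A_p\}\to A_u$, and take the defect $\II(A_u;A_p\mid A_q)$. This defect vanishes in the linear solution: given $A_u$, the variable $A_p$ is uniform on the coset of $\iota M_j$ specified by $A_q$.
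\end{itemize}
The other defects clearly vanish as well, and the joint entropy is $2\dim W$. This proves (a).

\smallskip
For (b), let $X$ be any solution. Each defect is at most $\eps=\eps(X)$. We build a Markov chain $X^1,X^2,\dots$, starting with a copy $X^1$ of $X$. If $i$ is odd, sample $X^{i+1}$ from the distribution of $X$ conditioned on $B$ taking the value $B^i$. If $i$ is even, sample $X^{i+1}$ from the distribution of $X$ conditioned on $A$ taking the value $A^i$. Every $X^i$ is distributed as $X$, so it satisfies all the dependencies. Moreover, shifting the indices by an even number preserves the distribution of the chain. Put
\[
S^k=A^{2k+1},\qquad O_k=(Y^{2k-1},Z^{2k}),\qquad O_{\le k}=(O_1,\dots,O_k),
\]
and note that $S^k=A^{2k}$ for $k\ge1$. For a set $U$ of views define
\[
f_k(U)=\HH(S^k_U\mid O_{\le k}).
\]
Then $0\le f_k(U)\le\HH(A_U)=f_0(U)$. We show that the numbers $f_k(i)$ form the required profile.

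By (\ref{step}), for each view $u$ the variable $S^k_u$ is a function of $S^{k-1}_u$ and $O_k$. Hence
\begin{equation}\label{function}
\text{$S^k_u$ is a function of $S^0_u$ and $O_{\le k}$.}
\end{equation}
The Markov property gives
\[
\II(S^0,O_{\le k};Y^{2k+1})\le\II(A;Y)\quad\text{and}\quad\II(S^0,O_{\le k},Y^{2k+1};Z^{2k+2})\le\II(B;Z).
\]
By the chain rule it follows that
\begin{equation}\label{fresh}
\II(S^0,O_{\le k};O_{k+1})\le\eps,\qquad\text{and so}\qquad\II(S^0;O_{\le k})\le k\eps.
\end{equation}
From (\ref{function}) and (\ref{fresh}) we obtain, for any sets $U,P,Q$ of views,
\begin{align}
\II(S^k_U;S^0_P\mid S^0_Q,O_{\le k})&\le\II(S^0_U;S^0_P\mid S^0_Q,O_{\le k})\notag\\
&\le\II(S^0_U;S^0_P\mid S^0_Q)+\II(S^0_U;O_{\le k}\mid S^0_P,S^0_Q)\notag\\
&\le\II(A_U;A_P\mid A_Q)+k\eps.\label{indep}
\end{align}
Suppose in addition that $\{A_V,A_P\}\to A_U$. Given $S^0_P$ and $O_{\le k}$ we know $S^k_P$, and then $S^k_V$ determines $S^k_U$. Thus $\HH(S^k_U\mid S^0_P,S^0_Q,O_{\le k})\le f_k(V)$. Adding (\ref{indep}) yields
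\begin{equation}\label{key}
\HH(S^k_U\mid S^0_Q,O_{\le k})\le f_k(V)+\II(A_U;A_P\mid A_Q)+k\eps.
\end{equation}
With $Q=\emptyset$, this shows that
\begin{equation}\label{compare}
|f_k(U)-f_k(V)|\le(k+1)\eps\quad\text{whenever $U$ and $V$ were compared.}
\end{equation}
In particular, $f_k(u)$ is within $(k+1)\eps$ of $f_k(i)$ for every basic view $u$ with name $i$. We now check the three types of conditions.

\smallskip
\textbf{Type (A).} Let $U$ be a set of basic views and let $u\notin U$ be basic. By (\ref{function}) and (\ref{indep}),
\[
0\le f_k(u)+f_k(U)-f_k(U\cup\{u\})=\II(S^k_u;S^k_U\mid O_{\le k})\le\II(S^k_u;S^0_U\mid O_{\le k})\le(k+1)\eps.
\]
So $f_k$ is additive on sets of basic views, up to an error $O((k+1)\eps)$. Together with (\ref{compare}), this gives (A$'$) with $\delta=O(\eps)$.

\smallskip
\textbf{Type (B).} By (\ref{shift}) and (\ref{step}), given $O_{k+1}$ the three variables
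\[
S^k_{u'}=A^{2k+1}_{u'},\qquad B^{2k+1}_u=B^{2k+2}_u,\qquad A^{2k+2}_u=S^{k+1}_u
\]
determine each other. Therefore $f_{k+1}(u)=\HH(S^k_{u'}\mid O_{\le k+1})$, and (\ref{function}) and (\ref{fresh}) give
\[
0\le f_k(u')-f_{k+1}(u)=\II(S^k_{u'};O_{k+1}\mid O_{\le k})\le\eps.
\]
Since $u'$ was compared with $v$, we get (B$'$) with $\delta=O(\eps)$.

\smallskip
\textbf{Type (C).} Using the shift invariance of the chain and then (\ref{key}), we have
\begin{align*}
f_{2k}(u)&\le\HH(S^k_q\mid O_{\le k})+\HH(S^{2k}_u\mid S^k_q,O_{k+1},\dots,O_{2k})\\
&=f_k(q)+\HH(S^k_u\mid S^0_q,O_{\le k})\\
&\le f_k(q)+f_k(v)+(k+1)\eps.
\end{align*}
Since $q$ was compared with $w$, we get (C$'$) with $\delta=O(\eps)$.

\smallskip
All implied constants depend only on the scheme, which proves (b).
\end{proof}

Combining the last two results reduces Theorem~\ref{network} to a statement about sequences of real numbers.

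\begin{lemma}\label{scheme}
Fix a scheme, a name $g$, a real number $\theta\ge0$ and rational numbers $c_i$ indexed by the names. Suppose that the following hold.
\begin{enumerate}
\item[(i)] There is a constant $K\ge0$ such that every $\delta$-profile satisfies
\[
\sum_ic_if_0(i)\ge\theta f_0(g)-K\delta.
\]
\item[(ii)] There is a sequence of realizations with $M_g\ne0$ in which $\dim M_i=O(\dim M_g)$ for all $i$ and $\sum_ic_i\dim M_i\le(\theta+o(1))\dim M_g$.
\end{enumerate}
Then there is a network with value $m-\theta$ for some integer $m$.
\end{lemma}

\begin{proof}
Take the system, the form $\eps$ and the constant $C$ from Proposition~\ref{simulate}. Choose a positive integer $s$ such that all $sc_i$ are integers. Choose a multiple $R\ge2$ of $s$ such that the linear solutions arising from (ii) have joint entropy at most $R\dim M_g$.

Add variables $T_1,\dots,T_R$ and $T'_1,\dots,T'_R$, and let $E$ be the set of all variables. Impose the dependencies $\{T_1,\dots,T_R\}\to E$ and $\{A_g,T'_j\}\to T_j$ for every $j$. Put $\eps'=\sum_j\II(T_j;T'_j)$. In every solution $\HH(T_j)\le\HH(A_g)+\II(T_j;T'_j)$, and hence $\HH(X_E)\le R\,\HH(A_g)+\eps'$. By (i) and Proposition~\ref{simulate}(b), the form
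\[
\psi=s\Big(\sum_ic_i\HH(A_i)+\lceil KC\rceil\eps+\lceil\theta\rceil\eps'\Big)
\]
satisfies
\[
\psi(X)\ge s\theta\big(\HH(A_g)+\eps'\big)\ge\frac{s\theta}R\,\HH(X_E).
\]

Now take a linear solution arising from (ii), and let $d=\dim M_g$. After adding unused random bits, we may assume that it is a linear function of a uniform $(x_1,\dots,x_R)\in(\mathbb F_2^d)^R$ with $A_g=x_1$. Put $T_1=x_1+x_2$ and $T_j=x_j$ for $j\ge2$, and put $T'_j=T_j+x_1$ for all $j$. This is a linear solution of the enlarged system with $\eps=\eps'=0$ and $\HH(X_E)=Rd$. Along the sequence in (ii), the ratio $\psi(X)/\HH(X_E)$ therefore tends to $s\theta/R$.

Lemma~\ref{form} gives a network with value $m'-s\theta/R$ for an integer $m'$. Take the disjoint union of $R/s$ copies of it.
\end{proof}

\subsection{Choosing the scheme}

Let $N_\ell$ be the module with basis $e_1,\dots,e_\ell$ in which $\sigma e_i=e_{i+1}$ for $i<\ell$ and $\sigma e_\ell=0$. Let $N_0=0$. Then $\sigma N_\ell\cong N_{\ell-1}$ for $\ell\ge1$, and $\dim\sigma^kN_\ell=\max\{\ell-k,0\}$. We write $aM$ for the direct sum of $a$ copies of $M$. In the proof below we use the same letter for a name and for its module.

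\begin{proof}[Proof of Theorem~\ref{network}]
We verify the hypotheses of Lemma~\ref{scheme} in two cases.

\smallskip
\textbf{Case 1:} $\theta=\tau$.

\smallskip
The names are $G,G',D,M,M',P,Q$, and $G$ plays the role of $g$. The conditions are
\[
G'\cong\sigma G,\qquad G\cong2G'\oplus D,\qquad M'\cong\sigma M,\qquad 3M\cong G\oplus P\oplus Q,
\]
and that $M$ has a submodule isomorphic to $P$ with quotient isomorphic to $Q$.

Consider a $\delta$-profile, and put $g_k=f_k(G)$, $m_k=f_k(M)$ and $\eta=\delta+f_0(D)$. The first two conditions give $g_k\le2g_{k+1}+3(k+1)\eta$. By induction,
\[
g_k\ge2^{-k}g_0-3k\eta.
\]
The last two conditions give $3m_k\ge g_k+m_{2k}-2(k+1)\delta$. Hence for $k\ge1$,
\[
3m_k-m_{2k}\ge2^{-k}g_0-7k\eta.
\]
Put $k=2^j$, multiply by $3^{-j-1}$ and sum over $j\ge0$. The left side telescopes to $m_1$, as the $m_k$ are bounded. Since $\sum_j2^j3^{-j-1}=1$, we obtain $m_1\ge\tau g_0-7\eta$. Finally $f_0(M')\ge m_1-\delta$, so
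\[
f_0(M')+7f_0(D)\ge\tau f_0(G)-8\delta.
\]
This is (i).

For (ii), take positive integers $L$ and $c$, and let
\[
G=\bigoplus_{\ell=1}^Lc\,2^{L-\ell}N_\ell,\qquad G'=\sigma G,\qquad D=cN_L.
\]
Then $G\cong2G'\oplus D$. In particular, $\dim\sigma^kG\ge2\dim\sigma^{k+1}G$, and so $\dim\sigma^kG\le2^{-k}\dim G$. Also $\dim D\le L2^{1-L}\dim G$. Put $a_\ell=0$ for $\ell>L$, and solve the equations
\[
3a_\ell=c\,2^{L-\ell}+a_{2\ell-1}+2a_{2\ell}+a_{2\ell+1}
\]
successively for $\ell=L,L-1,\dots,1$. The solutions are non-negative rational multiples of $c$, and we choose $c$ so that they are integers. Let
\[
M=\bigoplus_{\ell\ge1} a_\ell N_\ell,\qquad P=\bigoplus_{\ell\ge1} a_\ell N_{\lfloor\ell/2\rfloor},\qquad Q=\bigoplus_{\ell\ge1} a_\ell N_{\lceil\ell/2\rceil},\qquad M'=\sigma M.
\]
The module $N_\ell$ has a submodule $N_{\lfloor\ell/2\rfloor}$ with quotient $N_{\lceil\ell/2\rceil}$. The equations for the $a_\ell$ say precisely that $3M\cong G\oplus P\oplus Q$. Thus we have a realization.

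For each $\ell$ we have $\dim\sigma^{2k}N_\ell=\dim\sigma^kN_{\lfloor\ell/2\rfloor}+\dim\sigma^kN_{\lceil\ell/2\rceil}$. Therefore
\[
3\dim\sigma^kM=\dim\sigma^kG+\dim\sigma^{2k}M.
\]
For $k=0$ this gives $\dim M=\frac12\dim G$, so all the modules have dimension at most $\dim G$. Iterating from $k=1$ gives
\[
\dim M'=\sum_{j\ge0}3^{-j-1}\dim\sigma^{2^j}G\le\tau\dim G.
\]
Letting $L\to\infty$ proves (ii).

\smallskip
\textbf{Case 2:} $\theta$ is algebraic.

\smallskip
We may add an integer to $\theta$, so assume that $\theta\ge0$. Every real number field is generated by a Pisot number (see \cite[Chapter~I]{Sa}). This is a real algebraic integer greater than $1$ whose other conjugates all have absolute value less than $1$. Let $t\in(0,1)$ be the reciprocal of a Pisot number that generates $\mathbb Q(\theta)$. Let $p(x)=\sum_{i=0}^dp_ix^i$ be an irreducible integer polynomial with root $t$. All other roots of $p$ have absolute value greater than $1$. Write $\theta=\sum_{i<d}c_it^i$ with rational $c_i$.

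The names are $G_0,\dots,G_d,D,D'$, and $G_0$ plays the role of $g$. The conditions are $G_{i+1}\cong\sigma G_i$ for $i<d$, and
\begin{equation}\label{poly}
D\oplus\bigoplus_{p_i>0}p_iG_i\ \cong\ D'\oplus\bigoplus_{p_i<0}|p_i|G_i.
\end{equation}

Consider a $\delta$-profile, and put $g_k=f_k(G_0)$ and $\eta=\delta+f_0(D)+f_0(D')$. The implied constants below depend only on $p$. We have $f_k(G_i)=g_{k+i}+O((k+1)\delta)$, and thus by (\ref{poly}),
\[
e_k:=\sum_{i=0}^dp_ig_{k+i}=O((k+1)\eta).
\]
The power series $(x-t)/p(x)=\sum_jq_jx^j$ has radius of convergence greater than $1$, so $\sum_j(j+1)|q_j|$ is finite. As the $g_k$ are bounded, we may rearrange the sum and obtain, for $i<d$,
\[
g_{i+1}-tg_i=\sum_{j\ge0}q_je_{i+j}=O(\eta).
\]
Hence $f_0(G_i)=t^ig_0+O(\eta)$. So there is a positive integer $K$ such that every $\delta$-profile satisfies
\begin{equation}\label{twosided}
\Big|\sum_{i<d}c_if_0(G_i)-\theta f_0(G_0)\Big|\le K\big(\delta+f_0(D)+f_0(D')\big).
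\end{equation}
This gives (i), where the coefficients are $c_i$ for $G_i$ with $i<d$, zero for $G_d$, and $K$ for both $D$ and $D'$.

For (ii), take a positive integer $L$ and let $a_\ell=\lfloor t^{\ell-L}\rfloor$, which is zero for $\ell>L$. Put $G_0=\bigoplus_{\ell\ge1}a_\ell N_\ell$ and $G_i=\sigma^iG_0$. The multiplicity of $N_\ell$ in $G_i$ is $a_{\ell+i}$. Since $p(t)=0$, the sum $\sum_ip_ia_{\ell+i}$ is $O(1)$, and it vanishes for $\ell>L$. So (\ref{poly}) can be satisfied with $D$ and $D'$ of dimension $O(L^2)$, while $\dim G_0$ grows exponentially with $L$. Applying (\ref{twosided}) to the $0$-profile of this realization and letting $L\to\infty$ proves (ii).
\end{proof}

\section{Concluding remarks}\label{rema}

The graph $H$ in Theorem~\ref{main} is explicit but very large, and so is the uniformity in Theorem~\ref{hyperthm}. We made no attempt to reduce them. In both theorems the upper bound has the form $O(n^{m-\theta})$, so the factor $n^{o(1)}$ is needed only in the constructions. Our results do not bear on the original conjecture of Erd\H os and Simonovits, where $H=K_2$.

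The proof of Lemma~\ref{scheme} also gives a statement about entropy alone. There is an integer combination of the joint entropies of finitely many random variables whose infimum, relative to their total entropy and subject to finitely many functional dependencies, is transcendental.

We close with some conjectures. The value of a network is the supremum of a computable sequence of rationals, as one sees by listing its linear solutions. We expect that, modulo integers, this is the only restriction.

\begin{conjecture}
If $\alpha$ is the supremum of a bounded computable sequence of rationals, then there are an integer $m$ and a graph $H$ such that $\ex(n,H,B_2)$ has exponent $m+\alpha$.
\end{conjecture}

By Theorem~\ref{main}, this holds for all algebraic $\alpha$ and for $\alpha=-\tau$. The proof of Lemma~\ref{graph} relies on triangles, and by Letzter's theorem a forbidden tree gives only integer exponents. We believe that bipartite graphs with cycles behave differently.

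\begin{conjecture}
There are bipartite graphs $H$ and $F$ such that $\ex(n,H,F)$ has an irrational exponent.
\end{conjecture}

Finally, the large uniformity in Theorem~\ref{hyperthm} should not be necessary.

\begin{conjecture}
There is a finite family $\cF$ of $3$-uniform hypergraphs such that $\ex_3(n,\cF)$ has an irrational exponent.
\end{conjecture}

\end{document}
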